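\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\agbr}[1]{\langle #1\rangle}
\newcommand{\zho}{\{0,\tfrac12,1\}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ncrank}{nc-rank}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\MM}{MM}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\OPT}{OPT}

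\title{Fractional Linear Matroid Parity in Matrix Evaluation Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oki and Soma represented the fractional linear matroid parity problem on $m$ lines in $\K^n$ by a symbolic matrix. They found a primal optimum in $O(mn^{\omega-1})$ time and a dual optimum in $O(mn^{\omega+1})$ time.
We show that both can be found, up to logarithmic factors, in the time needed to evaluate the matrix once and compute its rank.
This is $\tO(m+n^\omega)$ for vectors with boundedly many nonzero entries, and $\tO(mn^{1+\varepsilon}+n^{O_\varepsilon(1)})$ for arbitrary vectors and every $\varepsilon>0$.
The primal bound also holds for ordinary linear matroid parity and intersection, where it improves the bounds of Cheung, Lau, and Leung and of Harvey.
We further prove that the fractional matroid parity polytope is a linear image of an ordinary matroid parity polytope with $3m$ lines. We also answer in the negative a question of Oki and Soma on half-integral points.
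Finally, we solve the weighted problem with integer weights at most $W$ in $\tO(mn^\omega\log W)$ time; the bound of Oki and Soma is $O(mn^{\omega+4})$.
\end{abstract}

\section{Introduction}\label{sec:intro}
Many matching-type problems can be solved by computing the rank of a symbolic matrix.
Let $L=\{\ell_1,\dots,\ell_m\}$ be a family of two-dimensional subspaces $\ell_i=\agbr{a_i,b_i}$ of $\K^n$, called \emph{lines}.
The \emph{linear matroid parity problem} asks for a largest independent subfamily of $L$.
By a theorem of Lov\'asz~\cite{Lovasz}, its optimal value is half the rank of
\begin{equation}\label{eq:A}
 A=\sum_{i=1}^m x_iA_i,\qquad A_i=a_i\wedge b_i:=a_ib_i^\top-b_ia_i^\top .
\end{equation}
The \emph{fractional} problem~\cite{VV,CLVa,CLVb} is a half-integral relaxation that contains linear matroid intersection.
Oki and Soma~\cite{OS} proved that its optimal value is half the non-commutative rank of $A$, and that a blow-up of order two attains this rank.

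The optimal \emph{value} of either problem is thus obtained by evaluating one matrix at a random point and computing its rank.
Finding a \emph{solution} has been more expensive.
The fastest algorithms for linear matroid intersection~\cite{Harvey}, parity~\cite{CLL}, and fractional parity~\cite{OS} take $O(mn^{\omega-1})$ time, where $\omega$ is the matrix multiplication exponent.
They scan the input in blocks of $n$ lines and spend $O(n^\omega)$ time on each block, so they gain nothing from sparsity or from rectangular matrix multiplication.
For the canonical dual solution, the \emph{dominant 2-cover}, the bound in~\cite{OS} is $O(mn^{\omega+1})$.
This paper removes the gap between computing the value and computing the solutions.

\subsection{Contributions}
Let $\MM(n,m)$ bound the time for multiplying an $n\times m$ matrix by an $m\times n$ matrix, or an $n\times n$ matrix by an $n\times m$ matrix.
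Let $s_i$ be the number of coordinates in which $a_i$ or $b_i$ is nonzero.
We call
\[
 \tau:=n^\omega+\min\Bigl\{\MM(n,m),\ \sum_{i=1}^m s_i^2\Bigr\}
\]
the \emph{evaluation time}. The notation $\tO$ hides powers of $\log m$.

\subsubsection{Primal and Dual Solutions in Evaluation Time}
\begin{theorem}\label{thm:main}
With high probability, one can find
\begin{enumerate}
 \item[(1)] a half-integral maximum fractional matroid matching in $\tO(\tau)$ time,
 \item[(2)] the dominant 2-cover in $O(\tau)$ time, and
 \item[(3)] a maximum (integral) matroid matching in $\tO(\tau)$ time.
\end{enumerate}
\end{theorem}

We always have $\tau=O(mn^{\omega-1})$, and $\tau$ is smaller in the following cases.

\paragraph{Dense inputs.}
Let $\omega(k)$ be the exponent of $\MM(n,n^k)$.
The function $\omega(k)-k$ is convex and tends to $1$ as $k\to\infty$~\cite{LR}.
If $\omega>2$, it follows that $\omega(k)<\omega+k-1$ for all $k>1$.
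So Theorem~\ref{thm:main} lowers the exponent of the primal algorithms whenever $m=n^k$ with $k>1$.
(If $\omega=2$, their exponent is already optimal for dense inputs.)
Cutting the matrices into blocks of $n^k$ columns, with $k$ large, also gives
\[
 \tau=O\bigl(mn^{1+\varepsilon}+n^{O_\varepsilon(1)}\bigr)\qquad\text{for every }\varepsilon>0 .
\]
For tall dense inputs this is within a factor $n^\varepsilon$ of the input size.

\paragraph{Sparse inputs.}
If $s_i=O(1)$ for all $i$, then $\tau=O(m+n^\omega)$.
For example, graphic matroid parity with $n$ vertices and $m$ pairs of edges is solved in $\tO(m+n^\omega)$ time.
This improves Terao's recent bound $\tO(n^{3/2}\sqrt m+\sqrt n\,m)$~\cite{TeraoG} when $m$ is polynomially larger than $n^{2\omega-3}$.
With $\omega\le 9/4$~\cite{OAI,AvdBZ}, this threshold is at most $n^{3/2}$.

\subsubsection{Fractional Parity as a Projection of Ordinary Parity}
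We sharpen the matrix representation of~\cite{OS} to an exact reduction.
Replace each line by three explicit lines in $\K^{2n}$.
The fractional matroid parity polytope is then a linear image of the ordinary matroid parity polytope of the new lines (Theorem~\ref{thm:lift}).
Hence any algorithm for linear matroid parity, weighted or not, solves the fractional problem.

Oki and Soma left open whether a matrix $B(y)$, on which their analysis rests, has full column rank at every half-integral point $y$ of the polytope.
We give a counterexample with five lines (Proposition~\ref{prop:counter}).

\subsubsection{Weighted Problem}
Combining our dual algorithm with cost scaling, we solve the weighted fractional problem in $\tO(n\MM(n,m)\log W)$ time for integer weights in $[0,W]$ (Theorem~\ref{thm:weighted}).
Table~\ref{tab} collects the bounds.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
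Task & Earlier bound & This paper\\
\midrule
Fractional parity, primal & $O(mn^{\omega-1})$~\cite{OS} & $\tO(\tau)$\\
Dominant 2-cover & $O(mn^{\omega+1})$~\cite{OS} & $O(\tau)$\\
Linear matroid parity, intersection & $O(mn^{\omega-1})$~\cite{CLL,Harvey} & $\tO(\tau)$\\
Weighted fractional parity & $O(mn^{\omega+4})$~\cite{OS} & $\tO(n\MM(n,m)\log W)$\\
\midrule
Fractional parity, deterministic & $O(m^4n^\omega)$~\cite{CLVa} & $O(mn^2)$, via~\cite{HI}\\
Weighted, deterministic & $O(m^4n^{\omega+3})$~\cite{GP} & $O(m^3n)$, via~\cite{IK}\\
\bottomrule
\end{tabular}
\caption{Numbers of arithmetic operations. The first four rows are randomized. The earlier bounds in the last two rows are as counted in~\cite{OS}.}\label{tab}
\end{table}

\subsection{Related Work and Future Directions}
\paragraph{Matrix representations.}
The representation of~\cite{OS} was extended to weights by Hirai, Iwamasa, Oki, and Soma~\cite{HIOS}, and was used for a quasi-NC algorithm by Gurjar, Oki, and Raj~\cite{GOR}.
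Hirai~\cite{Hirai} recovered the fractional polytope from the exponent vectors of the minors of the second blow-up. This is the closest precursor of Theorem~\ref{thm:lift}, whose additional point is that an ordinary parity instance suffices.
Iwamasa~\cite{Iwamasa} proved that blow-ups of order $r$ attain the non-commutative rank for all coefficients of rank at most $r$.

\paragraph{Origin of the techniques.}
Our primal algorithm uses the rule by which Karp, Upfal, and Wigderson~\cite{KUW} discard edges in their parallel matching algorithm.
We analyze it by the double counting of the sampling lemma~\cite{GW}.
Reading usable elements off an inverse matrix goes back to Rabin and Vazirani~\cite{RV}.
What we add is an implementation of one round, for all lines at once, by a single Fitting decomposition and one evaluation in the transposed direction.
Our dual algorithm is in the spirit of Cheriyan's computation of the Gallai--Edmonds decomposition~\cite{Cheriyan}.
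The dual update in the weighted algorithm is of the Hungarian type used in~\cite{GP,HIOS}, and Hirai and Ikeda~\cite{HirIk} applied cost scaling to non-commutative determinants.

\paragraph{Input-sparsity time.}
Let $\nnz$ be the number of nonzero entries in the input.
The natural goal is $\tO(\nnz+n^\omega)$ time for all inputs.
Terao~\cite{TeraoA} asked for such a bound for linear matroid intersection and obtained it for $(1-\varepsilon)$-approximation.
We reach it exactly when the $s_i$ are polylogarithmic, and up to a factor $n^\varepsilon$ for tall dense inputs.
We do not reach it in general. The only steps of our unweighted algorithms that can exceed it are the evaluations (E1) and (E2) of Section~\ref{sec:toolbox}.
We also do not study bit complexity over $\mathbb{Q}$.

\subsection{Organization}
Section~\ref{sec:prelim} states the known results that we use.
Section~\ref{sec:lift} gives the reduction and the counterexample.
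Sections~\ref{sec:primal} and~\ref{sec:dual} prove the primal and dual parts of Theorem~\ref{thm:main}, and Section~\ref{sec:weighted} treats weights.

\section{Preliminaries}\label{sec:prelim}
We write $[m]=\{1,\dots,m\}$, $|y|=\sum_iy_i$, and $B_i=[\,a_i\ \ b_i\,]$.
The notation $S\le T$ means that $S$ is a subspace of $T$, and $T^\perp$ is the annihilator of $T$ under the standard bilinear form.
As in~\cite{OS}, the input satisfies $n\le 2m$, and an operation in $\K$ takes unit time.

Random scalars are drawn uniformly from a finite set $R\subseteq\K$.
By the Schwartz--Zippel lemma, a nonzero polynomial of degree $d$ vanishes at a random point with probability at most $d/|R|$.
\emph{With high probability} means with failure probability at most any prescribed inverse polynomial in $m$, provided that $|R|$ is a large enough polynomial in $m$ (and in $\log W$ in Section~\ref{sec:weighted}).
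A finite field that is too small is replaced by an extension, at the cost of logarithmic factors.
This changes neither the matroid matchings nor, by Theorem~\ref{thm:lift}, the fractional ones. The dominant 2-cover, being unique, is Galois invariant and so is defined over $\K$.

\subsection{Linear Matroid Parity}
We identify lines with their indices.
A set $N\subseteq[m]$ is a \emph{matroid matching} if $\dim\sum_{i\in N}\ell_i=2|N|$, and a \emph{parity base} if also $2|N|=n$.
The \emph{matroid parity polytope} is the convex hull of the incidence vectors of matroid matchings.

\begin{theorem}[\cite{Lovasz}]\label{thm:lovasz}
The rank of $A$ is twice the maximum size of a matroid matching. If $n$ is even, then
\[
 \pf A=\sum_{N:\ \mathrm{parity\ base}}\det\,[B_i]_{i\in N}\prod_{i\in N}x_i .
\]
\end{theorem}

\begin{theorem}[\cite{CLL}]\label{thm:cll}
A maximum matroid matching can be found with probability at least $\frac12$ in $O(mn^{\omega-1})$ time.
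\end{theorem}

\subsection{Fractional Linear Matroid Parity}
A \emph{fractional matroid matching} is a vector $y\in\R^m_{\ge0}$ with
\[
 \sum_{i=1}^m y_i\dim(S\cap\ell_i)\le\dim S\qquad\text{for all }S\le\K^n .
\]
These vectors form a polytope $P$ whose extreme points lie in $\zho^m$~\cite{VV,CLVb}.
Put $\nu=\max_{y\in P}|y|$. A point $y\in P$ with $|y|=n/2$ is a \emph{fractional parity base}.

A \emph{nested 2-cover} is a pair $(S,T)$ with $S\le T\le\K^n$ and $\dim(S\cap\ell_i)+\dim(T\cap\ell_i)\ge2$ for all $i$.
Equivalently,
\begin{equation}\label{eq:cover}
 \ell_i\le T\quad\text{or}\quad \ell_i\cap S\ne\{0\}\qquad\text{for every }i\in[m].
\end{equation}
Its \emph{size} is $\dim S+\dim T$.

\begin{theorem}[\cite{CLVa,CLVb}]\label{thm:clv}
The minimum size of a nested 2-cover is $2\nu$. There is a unique minimum nested 2-cover $(S^*,T^*)$, called \emph{dominant}, such that $S^*\le S$ and $T\le T^*$ for every minimum nested 2-cover $(S,T)$.
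\end{theorem}

For $y\in\zho^m$, let $U_i$ be a $2\times2y_i$ matrix of distinct indeterminates, and put
$B(y)=[\,U_1\otimes B_1\ \cdots\ U_m\otimes B_m\,]$.

\begin{lemma}[{\cite[Lemma~4.6]{OS}}]\label{lem:OS}
If $y$ is an extreme point of $P$, then $B(y)$ has full column rank.
\end{lemma}

\subsection{Linear Algebra Toolbox}\label{sec:toolbox}
Ranks, inverses, row bases, and bases of kernels and images of $n\times n$ matrices are computed in $O(n^\omega)$ time.
The following two operations take $O(\tau)$ time, either by a rectangular product or line by line.
\begin{itemize}
 \item[(E1)] Given $2\times2$ matrices $C_i$, compute $\sum_iB_iC_iB_i^\top$.
 \item[(E2)] Given an $n\times n$ matrix $Z$, compute $b_i^\top Za_i$ for all $i$.
\end{itemize}

For a nonsingular skew-symmetric matrix $M$ (with zero diagonal, as always), we have
\begin{equation}\label{eq:pfupdate}
 \pf(M+\lambda\,a\wedge b)=(1+\lambda\,b^\top M^{-1}a)\pf M .
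\end{equation}
Indeed, the squares of the two sides agree by the matrix determinant lemma, and the two sides are polynomials in $\lambda$ with the same nonzero constant term.

For $H\in\K^{n\times n}$, the Fitting decomposition is $\K^n=\ker H^n\oplus\im H^n$.
Let $\Pi_H$ be the projection onto the first summand along the second.
It is computed in $O(n^\omega\log n)$ time by repeated squaring.

\begin{lemma}\label{lem:fitting}
In the expansion of $(I+sH)^{-1}$ as a Laurent series in $s^{-1}$, the coefficient of $s^0$ is $\Pi_H$.
\end{lemma}
\begin{proof}
Both summands are invariant under $H$.
On the first, $H$ is nilpotent and $(I+sH)^{-1}=\sum_{k=0}^{n-1}(-sH)^k$.
On the second, $H$ is invertible and $(I+sH)^{-1}=-\sum_{k\ge1}(-sH)^{-k}$.
\end{proof}

\section{Fractional Parity and Ordinary Parity}\label{sec:lift}
Let $u_1=(1,0)^\top$, $u_2=(0,1)^\top$, and $u_3=(1,1)^\top$.
The \emph{lift} $\widetilde L$ of $L$ consists of the $3m$ lines
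\[
 u_j\otimes\ell_i=\agbr{u_j\otimes a_i,\ u_j\otimes b_i}\le\K^2\otimes\K^n,\qquad (i,j)\in[m]\times[3].
\]
Its evaluation time is $O(\tau)$.
For $N\subseteq[m]\times[3]$, define $y^N\in\R^m$ by $y^N_i=\frac12|\{j:(i,j)\in N\}|$.

\begin{theorem}\label{thm:lift}
For every matroid matching $N$ of $\widetilde L$, the vector $y^N$ lies in $P$, and every extreme point of $P$ has this form.
Hence $P$ is the image of the matroid parity polytope of $\widetilde L$ under the map $z\mapsto\bigl(\frac12(z_{i1}+z_{i2}+z_{i3})\bigr)_{i\in[m]}$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:lift}}
\begin{proof}
Let $N$ be a matroid matching and $S\le\K^n$.
The subspaces $u_j\otimes(S\cap\ell_i)$ with $(i,j)\in N$ are independent and lie in $\K^2\otimes S$.
Thus $\sum_i2y_i^N\dim(S\cap\ell_i)\le2\dim S$, and so $y^N\in P$.

Now let $y$ be an extreme point.
If $y_i=1$, then $U_i\otimes B_i$ has the same column space as $I_2\otimes B_i$, so we may replace $U_i$ by $I_2=[\,u_1\ u_2\,]$.
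By Lemma~\ref{lem:OS}, the resulting matrix has a nonzero maximal minor.
For each $i$ with $y_i=\frac12$, this minor is a quadratic form in the two entries of $U_i$.
A nonzero binary quadratic form over an integral domain cannot vanish at all of $u_1,u_2,u_3$.
We can therefore substitute one of these three vectors for each such $U_i$ in turn and keep the minor nonzero.
The final columns are the basis vectors of a matroid matching $N$ of $\widetilde L$ with $y^N=y$.
\end{proof}

The matrix~\eqref{eq:A} of the lift is
\[
 \widetilde A=\sum_{i=1}^mY_i\otimes A_i,\qquad Y_i=\sum_{j=1}^3x_{ij}u_ju_j^\top .
\]
Theorems~\ref{thm:lovasz} and~\ref{thm:lift} give
\begin{equation}\label{eq:rank}
 \rank\widetilde A=4\nu .
\end{equation}
So the identity $\ncrank A=2\nu$ of~\cite{OS} says that $\ncrank A$ is the size of a maximum matroid matching of $\widetilde L$.

Hamada and Iwata~\cite{HI} solve linear matroid parity deterministically in $O(mn^2)$ time, and Iwata and Kobayashi~\cite{IK} find a parity base of optimal weight deterministically in $O(m^3n)$ time.
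Applying these algorithms to $\widetilde L$, with weight $w_i$ on the line $(i,j)$, gives the following.

\begin{corollary}
A maximum fractional matroid matching can be found deterministically in $O(mn^2)$ time.
For real weights, a fractional parity base of maximum weight can be found deterministically in $O(m^3n)$ time, if one exists.
\end{corollary}

\subsection{Non-extreme Half-integral Points}
Lemma~\ref{lem:OS} does not extend to all half-integral points of $P$.

\begin{proposition}\label{prop:counter}
Over any field, consider the following lines in $\K^5$:
\begin{gather*}
 \ell_1=\agbr{e_1,e_3},\qquad \ell_2=\agbr{e_2,e_4},\qquad \ell_3=\agbr{e_1+e_2,e_5},\\
 \ell_4=\agbr{e_3-e_5,\ e_1+e_4-e_5},\qquad \ell_5=\agbr{e_4-e_5,\ e_2+e_3-e_5}.
\end{gather*}
Then $y=\frac12\ones$ lies in $P$, but the square matrix $B(y)$ is singular.
\end{proposition}
\begin{proof}
The quotient $\K^5/\ell_4$ has the basis $f=e_4$, $g=e_5$, $h=e_2-e_4$.
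The images of $\ell_1,\ell_2,\ell_3$ in it are $\agbr{f,g}$, $\agbr{f,h}$, $\agbr{g,h}$.
Since $u_1,u_2,u_3$ are pairwise independent, $\{(1,1),(2,2),(3,3),(4,1),(4,2)\}$ is a matroid matching of the lift.
Hence $(\frac12,\frac12,\frac12,1,0)\in P$.
The symmetry $e_1\leftrightarrow e_2$, $e_3\leftrightarrow e_4$ gives $(\frac12,\frac12,\frac12,0,1)\in P$, and $y$ is the midpoint of these two points.

Write $[ij]=\det[\,U_i\ U_j\,]$ and put
\[
 \alpha=-[14][25],\quad \gamma=-[15][23],\quad \delta=[13][25],\quad \gamma'=-[13][24],\quad \delta'=[14][23].
\]
Consider
\[
\begin{split}
 z={}&U_3\otimes\alpha(e_1+e_2)+U_4\otimes\bigl(\gamma(e_3-e_5)+\delta(e_1+e_4-e_5)\bigr)\\
 &+U_5\otimes\bigl(\gamma'(e_4-e_5)+\delta'(e_2+e_3-e_5)\bigr).
\end{split}
\]
The coefficients of $e_1$ and $e_3$ are $\alpha U_3+\delta U_4$ and $\gamma U_4+\delta'U_5$. Both have zero determinant with $U_1$.
The coefficients of $e_2$ and $e_4$ are $\alpha U_3+\delta'U_5$ and $\delta U_4+\gamma'U_5$. Both have zero determinant with $U_2$.
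The Pl\"ucker relations give $\gamma+\delta=[12][35]$ and $\gamma'+\delta'=-[12][34]$.
So the coefficient of $e_5$ is $[12]\bigl([34]U_5-[35]U_4\bigr)$, which has zero determinant with $U_3$.
Over the field of rational functions, $z$ therefore lies in $U_1\otimes\ell_1+U_2\otimes\ell_2+U_3\otimes\agbr{e_5}$.
As $\alpha\ne0$, this is a nontrivial dependence among the columns of $B(y)$.
\end{proof}

\section{Algebraic Algorithm}\label{sec:primal}
By Theorem~\ref{thm:lift}, it suffices to solve the ordinary parity problem.
We discard lines until only $O(n)$ remain, keeping an optimal solution throughout, and then apply Theorem~\ref{thm:cll}.

\subsection{Algorithm Description}
For $F\subseteq[m]$, write $A_F(x)=\sum_{i\in F}x_iA_i$.
The algorithm fails if it has to invert a singular matrix.

\begin{algorithm}[ht]
\caption{Finding a maximum matroid matching}\label{alg:primal}
\begin{algorithmic}[1]
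 \State Find a row basis $J$ of $A(x)$ for a random $x\in R^m$. If $J=\emptyset$, return $\emptyset$.
 \State Delete the coordinates outside $J$. Let $r=|J|/2$, and let $E$ be the set of lines that are still two-dimensional.\label{ln:restrict}
 \While{$|E|>52r$}
  \State Choose $F\subseteq E$ of size $\lceil|E|/4\rceil$ and $x\in R^E$ uniformly at random.
  \State $M\gets A_E(x)$, \ $H\gets M^{-1}A_F(x)$, \ $Z\gets\Pi_HM^{-1}$
  \State $E'\gets F\cup\{i\in E\setminus F: b_i^\top Za_i\ne0\}$
  \If{$|E'|\le|E|/2$} $E\gets E'$\EndIf
 \EndWhile
 \State \Return a parity base contained in $E$, found by Theorem~\ref{thm:cll}
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:primal}
With high probability, Algorithm~\ref{alg:primal} finds a maximum matroid matching in $O((\tau+n^\omega\log n)\log m)$ time.
\end{theorem}

\subsection{Characterizing the Lines to Keep}
In this subsection the ambient dimension is $2r$, the set $E$ contains a parity base, and all parity bases are understood to be subsets of $E$.
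For $F\subseteq E$, let $\varphi(F)$ be the maximum of $|N\cap F|$ over parity bases $N$, and call the maximizers \emph{$F$-optimal}.
A line $i\in E\setminus F$ is \emph{useful for $F$} if it belongs to some $F$-optimal parity base.
Clearly $F$ and its useful lines together contain a parity base.
The first lemma shows that few lines are useful; the idea is from~\cite{KUW}.

\begin{lemma}\label{lem:sample}
If $F$ is a uniformly random $k$-subset of $E$, the expected number of lines useful for $F$ is at most $r(|E|-k)/(k+1)$.
\end{lemma}
\begin{proof}
If $i$ is useful for $F$, then $\varphi(F\cup\{i\})>\varphi(F)$, and so every $(F\cup\{i\})$-optimal parity base contains $i$.
A parity base has $r$ lines.
Hence each $(k+1)$-subset $Q$ of $E$ has at most $r$ elements $i$ that are useful for $Q\setminus\{i\}$.
The expectation is thus at most $r\binom{|E|}{k+1}/\binom{|E|}{k}=r(|E|-k)/(k+1)$.
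\end{proof}

The second lemma shows that one matrix identifies the useful lines.

\begin{lemma}\label{lem:test}
Fix $F\subseteq E$. With probability at least $1-r(r+2)/|R|$ over $x$, the matrix $M$ is nonsingular, $E'$ contains a parity base, and every line in $E'\setminus F$ is useful for $F$.
\end{lemma}
\begin{proof}
Let $M(t)=tA_F(x)+A_{E\setminus F}(x)$ and $f(x,t)=\pf M(t)$.
By Theorem~\ref{thm:lovasz}, $f$ has degree $\varphi(F)$ in $t$, with leading coefficient
\[
 g(x)=\sum_{N:\ F\text{-optimal}}\det\,[B_i]_{i\in N}\prod_{i\in N}x_i .
\]
Write $\partial_i$ for the derivative in $x_i$.
As $g$ is multilinear, $\partial_ig$ is a nonzero polynomial for $i\in E\setminus F$ exactly when $i$ is useful.
Fix an $F$-optimal parity base $N^*$.
With the stated probability, none of $f(x,1)$, $g(x)$, and $\partial_ig(x)$ for $i\in N^*\setminus F$ vanishes, since these are at most $r+2$ nonzero polynomials of degree at most $r$.
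Fix such an $x$. Then $M=M(1)$ is nonsingular.

For $i\in E\setminus F$, equation~\eqref{eq:pfupdate} gives
\[
 b_i^\top M(t)^{-1}a_i=\frac{\partial_if(x,t)}{f(x,t)} .
\]
Put $s=t-1$, expand both sides in $s^{-1}$, and compare the coefficients of $s^0$.
On the left, $M(t)=M(I+sH)$, so the coefficient is $b_i^\top\Pi_HM^{-1}a_i$ by Lemma~\ref{lem:fitting}.
On the right, the denominator has degree exactly $\varphi(F)$ and the numerator has degree at most $\varphi(F)$. So the coefficient is the ratio of their coefficients of degree $\varphi(F)$.
We obtain
\[
 b_i^\top Za_i=\frac{\partial_ig(x)}{g(x)} .
\]
This is zero if $i$ is not useful, and nonzero if $i\in N^*\setminus F$. In particular, $N^*\subseteq E'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:primal}}
\begin{proof}
With high probability, $|J|=\rank A$.
A row basis of a skew-symmetric matrix is also a column basis, so it indexes a nonsingular principal submatrix.
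By Theorem~\ref{thm:lovasz}, the instance obtained in Line~\ref{ln:restrict} has a parity base, and each of its parity bases is a maximum matroid matching of the input.

Consider an iteration in which $E$ contains a parity base.
By Lemma~\ref{lem:sample}, the expected number of useful lines is at most $3r$. So there are at most $12r$ of them with probability at least $\frac34$.
If this event and that of Lemma~\ref{lem:test} both occur, then
\[
 |E'|\le|E|/4+1+12r\le|E|/2 .
\]
Thus, whatever happened earlier, the iteration halves $E$ with probability at least $\frac12$.
By the Chernoff and union bounds, with high probability the loop ends after $O(\log m)$ iterations and $E$ contains a parity base throughout.

An iteration uses (E1) twice, (E2) once, and $O(n^\omega\log n)$ further operations. Deleting lines and coordinates does not increase these costs.
In the last step $|E|=O(r)$, so Theorem~\ref{thm:cll} takes $O(n^\omega)$ time.
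Its output can be checked in the same time, and we repeat it $O(\log m)$ times.
\end{proof}

This proves Theorem~\ref{thm:main}(3).
For part~(1), find a maximum matroid matching $N$ of $\widetilde L$ and output $y^N$.
Linear matroid intersection is the special case of~(3) with the lines $\agbr{(a_i,0),(0,b_i)}$.

\section{Finding the Dominant 2-Cover}\label{sec:dual}
We show that one random kernel vector determines the dominant 2-cover.

\begin{algorithm}[ht]
\caption{Finding the dominant 2-cover}\label{alg:dual}
\begin{algorithmic}[1]
 \State $M\gets\widetilde A(x)$ for a random $x\in R^{3m}$
 \State Take a random linear combination of a basis of $\ker M$, and write it as $u_1\otimes v+u_2\otimes v'$.
 \State $S\gets\agbr{A_1v,\dots,A_mv}$, \quad $T\gets S+\sum_{i:\,A_iv=0}\ell_i$
 \State \Return $(S,T)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:dual}
With high probability, Algorithm~\ref{alg:dual} returns $(S^*,T^*)$ in $O(\tau)$ time.
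\end{theorem}

The proof needs three lemmas.

\begin{lemma}\label{lem:kernel}
We have $A_i(T^*)^\perp\le S^*$ for all $i$. If $\rank M=4\nu$, then $\ker M\le\K^2\otimes(T^*)^\perp$.
\end{lemma}
\begin{proof}
Let $v\in(T^*)^\perp$. If $\ell_i\le T^*$, then $A_iv=0$.
Otherwise, by~\eqref{eq:cover}, we may choose the basis of $\ell_i$ with $a_i\in S^*$, which only rescales $A_i$. Then $A_iv=(b_i^\top v)a_i\in S^*$.

Hence $M$ maps $\K^2\otimes(T^*)^\perp$ into $\K^2\otimes S^*$.
The kernel of this restriction has dimension at least $2(n-\dim T^*-\dim S^*)=2n-4\nu$, so it is all of $\ker M$.
\end{proof}

\begin{lemma}\label{lem:uncross}
If $(S_1,T_1)$ and $(S_2,T_2)$ are nested 2-covers, then so is $(S_1\cap T_2,\ T_1+S_2)$.
\end{lemma}
\begin{proof}
The pair is nested because $S_1\le T_1$. We check~\eqref{eq:cover} for a line $\ell$.
If $\ell\le T_1$, we are done. Otherwise there is a nonzero $a\in\ell\cap S_1$, and we are done if $a\in T_2$.
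If $a\notin T_2$, then $\ell\not\le T_2$, so there is a nonzero $b\in\ell\cap S_2$.
Since $b\in T_2$ and $a\notin T_2$, we have $\ell=\agbr{a,b}\le T_1+S_2$.
\end{proof}

\begin{lemma}\label{lem:border}
If $q\in\K^n\setminus T^*$, then the matrix $[\,\widetilde A\ \ u_1\otimes q\,]$ has rank $4\nu+1$.
\end{lemma}
\begin{proof}
By dominance, a nested 2-cover of $L$ whose second member contains $q$ has size at least $2\nu+1$.

Add a coordinate $e_0$ and the line $\ell_0=\agbr{q,e_0}$.
We claim that every nested 2-cover $(S',T')$ of the enlarged instance has size at least $2\nu+2$.
The pair $(S,T)=(S'\cap\K^n,T'\cap\K^n)$ is a nested 2-cover of $L$.
By~\eqref{eq:cover} for $\ell_0$, one of three cases occurs.
\begin{itemize}
 \item $\ell_0\le T'$. Then $(S,T)$ has size at least $2\nu+1$, and $\dim T'=\dim T+1$.
 \item $S'$ contains a vector of $\ell_0$ outside $\K^n$. Then $\dim S'=\dim S+1$ and $\dim T'=\dim T+1$.
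 \item $q\in S$. By Lemma~\ref{lem:uncross}, $(S\cap T^*,T+S^*)$ and $(S^*\cap T,T^*+S)$ are nested 2-covers of $L$. Each contains $q$ in its second member. Their sizes add up to $\dim S+\dim T+2\nu$, so $\dim S+\dim T\ge2\nu+2$.
\end{itemize}
The claim holds in each case.

By Theorem~\ref{thm:clv} and~\eqref{eq:rank}, the lifted matrix of the enlarged instance has rank at least $4\nu+4$.
Up to the order of its rows and columns, this matrix is
\[
 \begin{bmatrix}\widetilde A&Y_0\otimes q\\-(Y_0\otimes q)^\top&O\end{bmatrix}.
\]
Deleting the last two rows leaves rank at least $4\nu+2$.
The columns of $Y_0\otimes q$ are combinations of $u_1\otimes q$ and $u_2\otimes q$.
So $[\,\widetilde A\ \ u_1\otimes q\ \ u_2\otimes q\,]$ has rank at least $4\nu+2$.
Deleting its last column leaves rank at least $4\nu+1$, and equality holds by~\eqref{eq:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
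For each $i$ with $\ell_i\not\le T^*$, fix $q_i\in\ell_i\setminus T^*$.
By~\eqref{eq:rank} and Lemma~\ref{lem:border}, with probability $1-O(mn/|R|)$ we have $\rank M=4\nu$ and $u_1\otimes q_i\notin\im M$ for all these $i$.
Skew-symmetry gives $\im M=(\ker M)^\perp$.
So, with high probability, the random kernel vector satisfies $q_i^\top v\ne0$, and hence $A_iv\ne0$, for all these $i$.

Lemma~\ref{lem:kernel} gives $S\le S^*$.
Since $A_iv=0$ only if $\ell_i\le T^*$, we also have $T\le T^*$.
On the other hand, $(S,T)$ satisfies~\eqref{eq:cover} by construction, because $A_iv\in\ell_i$.
As $(S^*,T^*)$ has minimum size, $(S,T)=(S^*,T^*)$.

It remains to bound the time.
The blocks of $M$ are formed by (E1), and the vectors $A_iv$ take $O(\sum_is_i)$ time.
Each of $S$ and $T$ is spanned by $O(m)$ known vectors $z_k$, each lying on an input line.
With high probability, this span is the image of $\sum_k\xi_kz_kz_k^\top$ for random $\xi_k\in R$.
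Indeed, by the Cauchy--Binet formula, the principal minor indexed by a row basis of $[z_k]_k$ is a nonzero polynomial in $\xi$.
This matrix is again formed by (E1).
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Weighted Fractional Linear Matroid Parity}\label{sec:weighted}
Let $w\in\{0,\dots,W\}^m$ with $W\ge2$.
Assume that a fractional parity base exists, which can be tested by~\eqref{eq:rank}.
For $c\in\Z^m$, let $\OPT(c)$ be the maximum of $c^\top y$ over fractional parity bases $y$.

\begin{theorem}\label{thm:weighted}
With high probability, a fractional parity base of maximum weight can be found in $\tO(n\MM(n,m)\log W)$ time, which is $\tO(mn^\omega\log W)$.
\end{theorem}

\subsection{Potentials and Tight Lines}
We will change the coordinates of $\K^n$ freely; this does not affect $P$.
Fix $c\in(2\Z)^m$.
A vector $p\in\Z^n$ is a \emph{potential} for $c$, in the current coordinates, if $p_j+p_k\ge c_i$ whenever $(A_i)_{jk}\ne0$.

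For a nonzero $a\in\K^n$, let $\val a=\min\{p_j:a_j\ne0\}$, and obtain $\hat a$ from $a$ by setting to zero the entries with $p_j>\val a$.
For each line $\ell_i$, take a coordinate $j$ of least $p_j$ among those on which $\ell_i$ does not vanish, and choose the basis so that $(a_i)_j\ne0=(b_i)_j$.
Then $\hat a_i$ and $\hat b_i$ are independent.
Put $d_i=\val a_i+\val b_i$.
Every nonzero entry $(j,k)$ of $A_i$ has $p_j+p_k\ge d_i$, and the entries with equality form the nonzero matrix $\hat a_i\wedge\hat b_i$.
Thus $p$ is a potential exactly when $d_i\ge c_i$ for all $i$.
The \emph{tight instance} consists of the lines $\hat\ell_i=\agbr{\hat a_i,\hat b_i}$ with $d_i=c_i$.
It is computed in $O(mn)$ time.

\begin{lemma}\label{lem:weak}
Every potential satisfies $\ones^\top p\ge\OPT(c)$.
If $N$ is a parity base of the lift of the tight instance, then $y^N$ is a fractional parity base of $L$, and $c^\top y^N=\ones^\top p=\OPT(c)$.
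\end{lemma}
\begin{proof}
For $N\subseteq[m]\times[3]$ with $|N|=n$, let $G$ be the square matrix with columns $u_j\otimes a_i$ and $u_j\otimes b_i$ for $(i,j)\in N$.
Multiply the two rows belonging to coordinate $k$ by $t^{p_k}$, and divide the columns by $t^{\val a_i}$ and $t^{\val b_i}$, respectively.
The result $G(t)$ is a polynomial matrix, and $G(0)$ has the columns $u_j\otimes\hat a_i$ and $u_j\otimes\hat b_i$. Moreover,
\[
 \det G(t)=t^{\,2(\ones^\top p-d^\top y^N)}\det G .
\]
If $N$ is a parity base of $\widetilde L$, the exponent must be nonnegative, so $\ones^\top p\ge d^\top y^N\ge c^\top y^N$.
By Theorem~\ref{thm:lift}, this proves the first assertion.
In the situation of the second assertion, $\det G(0)\ne0$.
Hence $\det G\ne0$ and the exponent is zero, while $d^\top y^N=c^\top y^N$ by tightness.
\end{proof}

\begin{lemma}\label{lem:step}
Suppose that the tight instance has no fractional parity base.
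Given its dominant 2-cover, one can find in $O(\MM(n,m))$ time new coordinates and a potential $p'$ with $\ones^\top p'\le\ones^\top p-1$.
\end{lemma}
\begin{proof}
Let $(S,T)$ be the dominant 2-cover.
Call a set of all coordinates with a common value of $p_j$ a \emph{level}.
For a subspace $X$, let $\hat X$ be spanned by the vectors $\hat z$ with $z\in X\setminus\{0\}$.
An echelon basis of $X$, with the coordinates sorted by $p$, shows that $\dim\hat X=\dim X$.
Each tight line is closed under $z\mapsto\hat z$, so $(\hat S,\hat T)$ also satisfies~\eqref{eq:cover} and is a minimum nested 2-cover.
Dominance gives $S\le\hat S$ and $\hat T\le T$, and therefore $S=\hat S$ and $T=\hat T$.

Thus $S$ and $T$ are direct sums of subspaces supported on single levels.
By Gaussian elimination in $O(n^\omega)$ total time, we find a change of coordinates inside each level after which $S$ and $T$ are spanned by the unit vectors indexed by sets $I\subseteq J$.
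Applying it to all lines takes $O(\MM(n,m))$ time.
Such a change keeps $p$ a potential and transforms the tight instance accordingly.

By Theorem~\ref{thm:clv}, $|I|+|J|<n$.
So one of the two classes $C=\{j:p_j\text{ even}\}$ and $C=\{j:p_j\text{ odd}\}$ satisfies $|I\cap C|+|J\cap C|<|C|$.
Obtain $p'$ from $p$ by adding $1$ on $I\cap C$ and subtracting $1$ on $C\setminus J$.
The sum decreases by at least one.

To see that $p'$ is a potential, consider a nonzero entry $(A_i)_{jk}$ and its slack $\sigma=p_j+p_k-c_i$.
There is nothing to check if $\sigma\ge2$.
If $\sigma=1$, then only one of $j,k$ lies in $C$, because $c_i$ is even. So the slack drops by at most one.
If $\sigma=0$, then both or neither of $j,k$ lie in $C$, and the entry belongs to $\hat a_i\wedge\hat b_i$ for a tight line.
If $\hat\ell_i\le T$, then $j,k\in J$. If $\hat\ell_i$ meets $S$, then $j\in I$ or $k\in I$.
In either case $p'_j+p'_k\ge p_j+p_k$.
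\end{proof}

\subsection{Proof of Theorem~\ref{thm:weighted}}
\begin{proof}
Let $h=\lceil\log_2(W+1)\rceil$ and $c^{(k)}_i=2\lfloor w_i/2^k\rfloor$ for $0\le k\le h$.
For $k=h,h-1,\dots,0$ we compute a potential $p$ for $c^{(k)}$ with $\ones^\top p=\OPT(c^{(k)})$.
For $k=h$, take $p=0$.

Given such a potential for $c^{(k+1)}$, replace it by $2p+\ones$.
Since $2c^{(k+1)}\le c^{(k)}\le2c^{(k+1)}+2\cdot\ones$, this is a potential for $c^{(k)}$, and its sum is
\[
 2\OPT(c^{(k+1)})+n\le\OPT(c^{(k)})+n .
\]
Compute the dominant 2-cover of the tight instance by Theorem~\ref{thm:dual}.
If its size is less than $n$, apply Lemma~\ref{lem:step} and repeat.
By Lemma~\ref{lem:weak}, there are at most $n$ such updates.
When the size is $n$, the tight instance has a fractional parity base, so its lift has a parity base by Theorem~\ref{thm:lift}.
Lemma~\ref{lem:weak} then gives $\ones^\top p=\OPT(c^{(k)})$.

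After the last scale, find a parity base $N$ of the lift of the tight instance by Theorem~\ref{thm:primal}.
By Lemma~\ref{lem:weak}, $y^N$ is optimal for $c^{(0)}=2w$.
In total there are $O(n\log W)$ dual steps, each taking $O(\MM(n,m))$ time, and one primal step taking $\tO(\MM(n,m))$ time.
By the union bound, all of them succeed with high probability.
\end{proof}

\end{document}
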